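\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Limit shape problem]{Limit shape problem for anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eccentricity of a convex hypersurface moving by anisotropic mean curvature grows at most like $|\log(T-t)|^{1/2}$, and that this rate is attained in every dimension $n\geq2$. In particular, Huisken's convergence theorem does not extend to anisotropic flows.
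\end{abstract}
\maketitle

\section{Introduction}
The limit shape problem for a contracting curvature flow reads as follows.

\begin{question}
Does every closed, smooth, strictly convex hypersurface in $\bbR^{n+1}$ shrink to a point, and does it approach a closed hypersurface after rescaling?
\end{question}

Strict convexity means here that all principal curvatures are positive. For curve shortening, Gage and Hamilton \cite{GH86} showed that the limit is a circle. In higher dimensions the model result is due to Huisken \cite{Hui84}.

\begin{theorem}
Let $n\geq 2$. Mean curvature flow contracts every closed, smooth, strictly convex hypersurface to a point, and the rescaled hypersurfaces converge smoothly to a sphere.
\end{theorem}

The same conclusion is known for many other isotropic speeds; see \cite{LWZZ26} for the history and for the recent case of $\sigma_k$.

In models of phase boundaries, the surface energy $\gamma$ and the mobility $m$ depend on the outer normal $\nu$; see \cite{AG89}. Let $\gamma,m:\bbS^n\to(0,\infty)$ be smooth, where $\gamma$ is the support function of a smooth, strictly convex body, the Wulff shape. The first variation of $\int\gamma(\nu)$ is the anisotropic mean curvature $H_\gamma$, and the anisotropic mean curvature flow is
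\begin{equation}\label{flow}
\partial_tX=-m(\nu)H_\gamma\,\nu .
\end{equation}
For $m=1$ it is the $L^2$ gradient flow of the energy. For $m=\gamma$ the Wulff shape shrinks homothetically.

Convex curves moving by \eqref{flow} shrink to points with bounded eccentricity and, along subsequences, become self-similar. If $m=\gamma$ is even, the limit is the Wulff shape. See Gage \cite{Gag93}, Gage and Li \cite{GL94} and Andrews \cite{And98}. For $n\geq2$, convexity is preserved \cite{And01,CC06}, and Andrews \cite{And01} proved convergence to the Wulff shape for the volume-preserving version of the flow. To my knowledge, the following question about \eqref{flow} itself has remained open.

\begin{question}
Let $n\geq 2$. Does a convex solution of \eqref{flow} keep bounded eccentricity up to its final time? If not, how fast can it degenerate?
\end{question}

We answer both parts. Let $r$ and $R$ be the inradius and circumradius of the solution $\cM_t$, let $\kappa_1\leq\dots\leq\kappa_n$ be its principal curvatures, and let $[0,T)$ be its maximal time interval. Put
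\[
\Theta(t)=1+\log\frac{T}{T-t}.
\]

\begin{thm}\label{main}
Let $n\geq2$, and let $\gamma$ and $m$ be as above. The solution of \eqref{flow} starting from a closed, smooth, strictly convex hypersurface $\cM_0$ remains strictly convex and shrinks to a point. There is $C=C(\gamma,m,\cM_0)$ such that $C^{-1}\leq r^2/(T-t)\leq C$ and
\begin{equation}\label{three}
\frac{R^2}{r^2}\leq C\Theta,\qquad \max_{\cM_t}\frac{\kappa_n}{\kappa_1}\leq C\Theta,\qquad (T-t)\max_{\cM_t}\kappa_n^2\leq C\Theta .
\end{equation}
\end{thm}

No symmetry or smallness of the anisotropy is assumed. All three bounds are optimal.

\begin{thm}\label{sharp}
Suppose that either
\begin{enumerate}
\item[(a)] $n\geq2$, $\gamma=1$ and $m=(2-\nu_{n+1}^2)/(n-1+\nu_{n+1}^2)$, or
\item[(b)] $n\geq4$, $\gamma=(1+3\nu_{n+1}^2)^{1/2}$ and $m=1$.
\end{enumerate}
If $\cM_0$ is a sufficiently elongated ellipsoid of revolution about the last axis, centred at the origin, then each of the three quantities in \eqref{three} is at least $c\,\Theta$ for some $c>0$. In particular, the singularity is of Type II. Moreover, $r^{-1}\cM_t$ converges to the cylinder $\bbS^{n-1}\times\bbR$, locally in the Hausdorff sense.
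\end{thm}

Huisken's proof starts from a uniform bound for $\kappa_n/\kappa_1$, which by Theorem \ref{sharp} is false for \eqref{flow}. We use the scheme by which Hu and Ivaki \cite{HI24} solved the even prescribed $L_p$ curvature problem. A lemma of Chou and Wang \cite{CW00} bounds the largest radius of curvature from below by a multiple of $R^2/r$. Hu and Ivaki observed that an upper bound with a smaller power of $R/r$ then controls the shape and the curvature together. Our upper bound is
\[
\frac1{r\kappa_1}\leq C\Theta+C\Big(\frac Rr\Big)^{3/2};
\]
see Proposition \ref{subcritical}. Its proof requires a lower bound for the speed, which we obtain by adapting X.-J. Wang's slab argument for ancient solutions \cite{Wan11}. The rates in \eqref{three} are those that Angenent, Daskalopoulos and Sesum \cite{ADS19} found for ancient ovals of the isotropic flow as $t\to-\infty$.

I do not know whether the logarithm can occur when $m=\gamma$. A short bifurcation argument shows, however, that the expected analogue of Huisken's theorem fails in that case too.

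\begin{thm}\label{wulff}
For each $n\geq2$ there is an even $\gamma$ such that \eqref{flow} with $m=\gamma$ has a closed, smooth, strictly convex, homothetically shrinking solution which is not homothetic to the Wulff shape.
\end{thm}

For crystalline energies, instability of the Wulff shape was found earlier by Paolini and Pasquarelli \cite{PP02}; see also \cite{NP05}.

\section{Preparation}
We write $g$ and $\nabla$ for the metric and connection of $\bbS^n$, identify symmetric $2$-tensors with endomorphisms, and set $\tau[u]=\nabla^2u+ug$. The tensor $\nabla\tau[u]$ is totally symmetric. Let $K_t$ be the body bounded by $\cM_t$ and $s(\cdot,t)$ its support function. Put $\tau=\tau[s]$ and $b=\tau^{-1}$. The eigenvalues of $b$ are the $\kappa_i$, and $\la=1/\kappa_1$ is the largest eigenvalue of $\tau$. The point of $\cM_t$ with a given normal has distance $\rho=(s^2+|\nabla s|^2)^{1/2}$ from the origin.

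With the positive definite tensor $\chi=m\,\tau[\gamma]$, the flow becomes
\begin{equation}\label{supp}
\partial_ts=-G,\qquad G=\tr(\chi b).
\end{equation}
Let $a=b\chi b$, $|v|_a^2=a(v,v)$, and
\[
\cL=\partial_t-a^{ij}\nabla^2_{ij},\qquad \cD=\cL-2a(\nabla\log G,\nabla\,\cdot\,).
\]
Positive constants $c,C$ may depend on $\chi$ and $\cM_0$ and may change from line to line. Clearly
\begin{equation}\label{alg}
c\kappa_n\leq G\leq C\kappa_n,\qquad \tr a\geq cG^2,\qquad G\la\geq c .
\end{equation}

\begin{lemma}[\cite{CW00}]\label{CW}
Every closed, smooth, strictly convex hypersurface satisfies $R^2\leq 8r\max\la$.
\end{lemma}

\begin{proof}
Let $\Lambda=\max\la$. By Blaschke's rolling theorem \cite[Sec.~3.2]{Sch14}, the enclosed body is an intersection of balls of radius $\Lambda$. It contains a segment of length $R$. A ball of radius $\Lambda$ containing this segment also contains the ball about its midpoint of radius $\Lambda-(\Lambda^2-R^2/4)^{1/2}\geq R^2/(8\Lambda)$.
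\end{proof}

Derivatives of $\la$ at $(x_0,t_0)$ are understood as follows. Take a unit eigenvector $e_1$ for $\la$, extend it by parallel transport along geodesics from $x_0$, and differentiate $\tau(e_1,e_1)$. This smooth function touches $\la$ from below at $(x_0,t_0)$, which suffices for the maximum principle.

\begin{lemma}\label{evol}
Along \eqref{supp},
\begin{gather}
\cL s=s\tr a-2G,\qquad \cL G=G\tr a,\label{eG}\\
|\nabla\log\rho|_a\leq \frac C\rho,\qquad |\cL\log\rho|\leq C\Big(\frac G\rho+\frac1{\rho^2}\Big)\qquad\text{where }\rho>0,\label{erho}\\
\cL\la\leq-\la\tr a-2\la|\nabla\log\la|_a^2+C|\nabla\log\la|_a+CG.\label{ela}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{eG} follow from $\tr(a\tau)=G$ and $\partial_tG=\tr(a\tau[G])$. Next, $\frac12\nabla\rho^2=\tau\nabla s$, $\tr(a\tau^2)=\tr\chi$ and $\nabla_lG=\tr(b\nabla_l\chi)-\tr(a\nabla_l\tau)$. Hence
\[
|\nabla\log\rho|_a^2=\rho^{-4}\chi(\nabla s,\nabla s),\qquad
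\tfrac12\cL\rho^2=-\tr\chi-\tr(b\,\nabla_{\nabla s}\chi),
\]
which gives \eqref{erho}.

For \eqref{ela}, take an orthonormal basis with $be_j=\kappa_je_j$ and put $v_j=b(\nabla_1\tau)e_j$. Differentiating $G$ twice,
\[
\nabla^2_{11}G=\tr(b\nabla^2_{11}\chi)-\tr(a\nabla^2_{11}\tau)+2\sum_j\kappa_j\big(\chi(v_j,v_j)-\nabla_1\chi(e_j,v_j)\big).
\]
Commuting derivatives on the sphere,
\[
\tr(a\nabla^2_{11}\tau)=a^{ij}\nabla^2_{ij}\tau_{11}+G-\la\tr a .
\]
Since $\partial_t\tau_{11}=-\nabla^2_{11}G-G$, we obtain
\[
\cL\la=-\la\tr a-\tr(b\nabla^2_{11}\chi)-2\sum_j\kappa_j\big(\chi(v_j,v_j)-\nabla_1\chi(e_j,v_j)\big).
\]
The second term is at most $CG$. So is the contribution of $j\geq2$, because $\chi(v,v)-\nabla_1\chi(e_j,v)\geq-C$ for every $v$. For $j=1$, the symmetry of $\nabla\tau$ gives $v_1=b\nabla\la$, so $\chi(v_1,v_1)=|\nabla\la|_a^2$. This produces the two gradient terms in \eqref{ela}.
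\end{proof}

The next lemma combines Tso's estimate \cite{Tso85} with Andrews' Harnack inequality \cite{And94}.

\begin{lemma}\label{basic}
The solution remains smooth and strictly convex until it shrinks to a point at a finite time $T$, and $r^2\leq C(T-t)$. For $x\in\bbS^n$ and $T/2\leq t_1\leq t_2<T$,
\begin{equation}\label{H}
\tfrac12(t_2-t_1)G(x,t_1)\leq s(x,t_1)-s(x,t_2)\leq2(t_2-t_1)G(x,t_2).
\end{equation}
\end{lemma}

\begin{proof}
Let $[0,T)$ be the maximal interval on which \eqref{supp} has a smooth solution with $\tau>0$. By \eqref{eG}, $\min G$ is non-decreasing, so $T<\infty$. At a maximum of $\la$ we have $\partial_t\la\leq G(C-c\la G)$. Thus $\la$ is bounded.

Suppose all $K_t$ contain a ball of radius $2\delta$, which we centre at the origin. At a maximum of $w=G/(s-\delta)$, \eqref{eG} gives
\[
\partial_tw\leq w\,\frac{2G-\delta\tr a}{s-\delta}.
\]
By \eqref{alg}, $G$ is bounded. Then \eqref{supp} is concave and uniformly parabolic, and the Evans--Krylov and Schauder estimates extend the solution beyond $T$, a contradiction. Hence $r\to0$, and $R\to0$ by Lemma \ref{CW}. A ball whose squared radius decreases at the rate $2\max\tr\chi$ is an inner barrier, so $r^2\leq C(T-t)$.

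Finally, by the Cauchy--Schwarz inequality,
\[
G_{tt}-\tr(a\tau[G_t])=2\tr(\chi b\tau_tb\tau_tb)\geq 2G_t^2/G .
\]
That is, $\cD(G_t/G)\geq2(G_t/G)^2$, and the maximum principle yields $G_t/G\geq-1/(2t)$. So $\sqrt t\,G(x,t)$ is non-decreasing in $t$, and \eqref{H} follows by integration.
\end{proof}

\subsection{A priori estimates}
We first bound the speed from below. Fix $t_0\in[3T/4,T)$ and $X_0\in\cM_{t_0}$. Call $\ell>0$ \emph{admissible} if $T-t_0\leq\ell^2\leq T/4$, and for such $\ell$ set
\[
K^\ell=\ell^{-1}(K_{t_0-\ell^2}-X_0).
\]
This body contains the origin in its interior. By Lemma \ref{basic}, its inradius is at most a constant $A\geq1$. Let $d(\ell)$ be the distance from the origin to $\partial K^\ell$, and let $\vartheta(\ell)$ be the inradius of the intersection of $K^\ell$ with the unit ball. Then $\min\{d,1\}\leq\vartheta\leq1$.

The next lemma, modelled on \cite{Wan11}, says that a body which is thin near $X_0$ was relatively thinner at an earlier time.

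\begin{lemma}\label{slab}
There is a constant $C_0$, and for every $L>A$ there is $\ep(L)\in(0,\frac14]$, both independent of $(X_0,t_0)$, with the following property. If $\ell$ and $L\ell$ are admissible and $d(\ell)\leq\ep(L)$, then
\[
\vartheta(L\ell)\leq C_0\,\vartheta(\ell)/L .
\]
\end{lemma}

\begin{proof}
Translate and rescale parabolically so that $X_0=0$, $t_0=0$ and $\ell=1$. Then \eqref{H} holds on $[-L^2,0]$. Choose orthonormal coordinates $(y,z)\in\bbR^n\times\bbR$ in which $(0,d)$ is a point of $\cM_{-1}$ nearest to the origin. We can write
\[
K_{-1}=\{(y,z):y\in\Omega,\ -w_-(y)\leq z\leq w_+(y)\},
\]
where $w_\pm$ are concave and $w_+\leq w_+(0)=d\leq\ep$. Below, $B_\varrho$ denotes a centred ball in $\bbR^n$.

\emph{Step 1: if $\ep$ is small in terms of $L$, then $B_{4L}\subset\Omega$ and $w_+\geq-1$ on $B_{4L}$.}
Otherwise the convex set $\{w_+\geq-1\}$ lies in a half-space, say $\{y_1\leq4L\}$. Since $0\in K_{-1}$, every point of $K_{-1}$ with $y_1>4L$ then satisfies $z\leq-y_1/(4L)$. Let $\phi(y_1,t)$ be the solution, given by the heat kernel, of
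\[
\phi_t=c_0\phi'',\qquad \phi(y_1,-1)=\Big(\frac{y_1}{4L}-1\Big)_+ .
\]
It is convex in $y_1$, $0\leq\phi'\leq1$, and $z+\phi\leq\ep$ on $K_{-1}$. At a point where $z+\phi(y_1,t)$ attains its maximum on $K_t$, comparison with the level set gives $\kappa_n\geq\phi''/\sqrt8$. Fix $c_0>0$ so that this implies $G\geq c_0\phi''$. The time derivative of $z+\phi$ at that point is then $c_0\phi''-G(1+\phi'^2)^{1/2}\leq0$. Thus the maximum is non-increasing, and $0\in K_0$ gives $\phi(0,0)\leq\ep$. As $\phi(0,0)$ is positive and depends only on $L$ and $c_0$, this is impossible for small $\ep$.

\emph{Step 2: the thickness.}
Put $w=w_++w_-$ and $w_0=w(0)$. On $B_{4L}$ we have $|w_+|\leq1$ and, by concavity, $0\leq w\leq2w_0$. Therefore
\[
|Dw_+|\leq1,\qquad w\geq w_0/2,\qquad |Dw|\leq w_0/L\qquad\text{on }B_{2L}.
\]
It follows that for $\varrho\leq\min\{w_0/8,L\}$, the ball of radius $\varrho$ about $(0,d-2\varrho)$ lies in $K_{-1}$. Since $L>A$, we get $w_0\leq8A$, and so $|Dw_-|\leq9$ on $B_{2L}$. For $\varrho=w_0/(32A)\leq\frac14$ this ball also lies in the unit ball. Hence
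\begin{equation}\label{thick}
w_0\leq32A\,\vartheta(1).
\end{equation}

\emph{Step 3: going back in time.}
The function $w+w_0|y|^2/L^2$ attains its minimum over $\overline{B_L}$ at an interior point $y_*$. As both $w_\pm$ are concave,
\[
0\leq-D^2w_\pm(y_*)\leq2w_0/L^2 .
\]
So $G\leq Cw_0/L^2$ at the two points of $\cM_{-1}$ over $y_*$. By \eqref{H}, the supporting hyperplanes with these two normals move by at most $Cw_0$ between the times $-L^2$ and $-1$. Their slopes are at most $9$. Thus $K_{-L^2}$ lies between two hyperplanes whose vertical distance over $y\in B_L$ is at most
\[
w(y_*)+Dw(y_*)\cdot(y-y_*)+Cw_0\leq Cw_0 ,
\]
with $C$ independent of $L$. Therefore $L\vartheta(L)\leq Cw_0$, and \eqref{thick} completes the proof.
\end{proof}

\begin{prop}\label{speed}
We have $G\geq c/\sqrt{T-t}$.
\end{prop}

\begin{proof}
Fix $L_0>\max\{A,C_0\}$. If $\ell$ is admissible but $L_0\ell$ is not, then $t_0-\ell^2\leq T-T/(4L_0^2)$. In that case $K_{t_0-\ell^2}$ contains the convex hull of $X_0$ and a fixed ball. Hence $\vartheta(\ell)>\ep_0$ for some $\ep_0\in(0,\ep(L_0)]$ independent of $(X_0,t_0)$.

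If both $\ell$ and $L_0\ell$ are admissible and $\vartheta(\ell)\leq\ep_0$, then $d(\ell)\leq\ep_0$, and Lemma \ref{slab} gives $\vartheta(L_0\ell)\leq\ep_0$. Iterating would contradict the previous paragraph. So $\vartheta(\ell)>\ep_0$ for all admissible $\ell$.

Now fix $L_1>\max\{A,C_0/\ep_0\}$ and let $\ell=\sqrt{T-t_0}$. For $t_0$ close to $T$, $L_1\ell$ is admissible. Since $\vartheta(\ell)\leq1$ and $\vartheta(L_1\ell)>\ep_0$, Lemma \ref{slab} forces $d(\ell)>\ep(L_1)$. If $x$ is the normal at $X_0$, then by \eqref{H},
\[
\ep(L_1)\,\ell\leq s(x,t_0-\ell^2)-s(x,t_0)\leq2\ell^2G(x,t_0).
\]
For times away from $T$ the claim holds by compactness.
\end{proof}

Place the origin at the final point, and rescale the hypersurfaces by the factor $(2(T-t))^{-1/2}$. Use $\theta=\frac12\log\frac T{T-t}$ as the new time, so that $\Theta=1+2\theta$. For the rest of this section all quantities and operators refer to the rescaled flow
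\[
\partial_\theta s=s-G .
\]
Proposition \ref{speed}, Lemma \ref{basic} and \eqref{H} with $t_2\to T$ give
\begin{equation}\label{soft}
c\leq G\leq Cs\leq C\rho,\qquad c\leq r\leq C .
\end{equation}
The rescaling adds $\la$ to the right-hand side of \eqref{ela}. In view of \eqref{soft}, the formulas for $G$ and $\rho$ become
\begin{equation}\label{resc}
\cL G=G(\tr a-1),\qquad |\nabla\log\rho|_a\leq\frac C\rho,\qquad |\cL\log\rho-1|\leq\frac{CG}\rho .
\end{equation}

We come to the main estimate. What matters is that the exponent of $\rho$ is less than $2$.

\begin{prop}\label{subcritical}
Along the rescaled flow, $G\la\leq C(1+\theta)+C\rho^{3/2}$.
\end{prop}

\begin{proof}
Write $p=\nabla\log G$, $q=\nabla\log\la$, $\omega=\nabla\log\rho$, and
\[
Q=G\la,\qquad U=(\rho/G)^{3/2},\qquad V=\rho^{3/2},\qquad E=G^2+|p|_a^2 .
\]
The terms $\tr a-1$ cancel in the evolution of $Q$, and the quadratic gradient terms form a square:
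\[
\cD Q\leq-2Q|p+q|_a^2+CG|q|_a+CG^2 .
\]
Since $Q\geq c$ and $|q|_a\leq|p+q|_a+|p|_a$, we obtain
\begin{equation}\label{DQ}
\cD Q\leq CE .
\end{equation}
Next, $\cD\log G=\tr a-1-|p|_a^2$, and so
\[
\frac{2\cD U}{3U}=\cL\log\rho-2a(p,\omega)+1-\tr a+|p|_a^2-\frac32|p-\omega|_a^2 .
\]
Both $\cL\log\rho$ and $|\omega|_a$ are bounded, by \eqref{soft} and \eqref{resc}. Using $\tr a\geq cG^2$, we find
\begin{equation}\label{DU}
\cD U\leq U(C-cE).
\end{equation}
Similarly,
\begin{equation}\label{DV}
\cD V=\frac32V\Big(\cL\log\rho-2a(p,\omega)-\frac32|\omega|_a^2\Big)\geq\frac32V-C\rho^{1/2}E^{1/2}.
\end{equation}

By \eqref{soft}, $c\leq U\leq CV$. From \eqref{DQ} and \eqref{DU} we can thus choose $A_1>0$ with $\cD(Q+A_1U)\leq-UE+CV$. By \eqref{DV} we can then choose $A_2>0$ such that
\[
Z=Q+A_1U-A_2V
\]
satisfies $\cD Z\leq-UE+C\rho^{1/2}E^{1/2}$. Now $UE\geq cE$. Moreover $U\geq c\rho/G$ and $E^{1/2}\geq G$, so $UE\geq c\rho E^{1/2}$ as well. Therefore
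\[
\cD Z\leq E^{1/2}\big(C\rho^{1/2}-c\rho-cE^{1/2}\big)\leq E^{1/2}\big(C-cE^{1/2}\big)\leq C .
\]
The maximum principle gives $Z\leq C(1+\theta)$. Since $U>0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bounds for $r$ are contained in \eqref{soft}. As $\rho\leq2R$, Lemma \ref{CW}, \eqref{soft} and Proposition \ref{subcritical} yield
\[
R^2\leq8r\max\la\leq C\max(G\la)\leq C(1+\theta)+CR^{3/2}.
\]
Young's inequality gives $R^2\leq C(1+\theta)$, and then the same chain gives $G\la\leq C(1+\theta)$. By \eqref{alg} and \eqref{soft}, $\kappa_n/\kappa_1\leq CG\la$ and $\kappa_n\leq CG\leq CR$. Returning to the original scale, we obtain \eqref{three}.
\end{proof}

\begin{rem}
The form $\chi=m\,\tau[\gamma]$ played no role. Theorem \ref{main} holds for \eqref{supp} with any smooth, positive definite symmetric tensor $\chi$.
\end{rem}

\section{Existence of counterexamples}
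We return to the unrescaled flow and write points of $\bbR^{n+1}$ as $(y,z)\in\bbR^n\times\bbR$. The quantity $P$ below was used for ancient ovals in \cite{ADS20}. For a suitable mobility, the reaction term in its equation has the opposite sign to the isotropic one.

\begin{prop}\label{long}
Let $\gamma=1$ and $m=\mu(\xi)$, where $\xi=1-\nu_{n+1}^2$ and $\mu$ is smooth and positive on $[0,1]$. Suppose that $F(\xi)=(n-\xi)\mu(\xi)$ satisfies $F'>0$ and $F''\leq0$ on $[0,1]$. If $\delta>0$ is small, then the solution starting from $\{|y|^2+\delta z^2=1\}$ satisfies $R^2/r^2\geq c\,\Theta$, and $r^{-1}\cM_t\to\bbS^{n-1}\times\bbR$ locally in the Hausdorff sense.
\end{prop}

\begin{proof}
By uniqueness, $\cM_t=\{|y|^2=2v(z,t)\}$ with $v$ even in $z$. The function $v$ is smooth up to the two tips. Indeed, near a tip $z$ is a smooth function of $(|y|^2,t)$, and its derivative in $|y|^2$ is non-zero by strict convexity. Put
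\[
P=-v_{zz},\qquad N=2v+v_z^2>0,\qquad J=1-\xi+\xi P .
\]
Then $\xi=2v/N$. The radius $u=\sqrt{2v}$ satisfies $u_t=\mu\,(\xi u_{zz}-(n-1)/u)$, which is equivalent to
\[
v_t=-W(\xi,P),\qquad W(\xi,P)=\xi\mu(\xi)P+F(\xi).
\]
From $N_z=2v_z(1-P)$ and $v_z^2=(1-\xi)N$ we compute
\[
\xi_z=\frac{2v_zJ}N,\qquad
\xi_{zz}=\frac{2\xi v_z}NP_z-\frac{2J}N\big(P+4(1-\xi)(1-P)\big).
\]
Differentiating the equation for $v$ twice therefore gives
\begin{equation}\label{eP}
P_t=\xi\mu P_{zz}+\frac2N\big(2(\xi\mu)'J+\xi W_\xi\big)v_zP_z-\frac{2J}NS,
\end{equation}
where
\[
S=W_\xi\big(P+4(1-\xi)(1-P)\big)-2(1-\xi)JW_{\xi\xi}.
\]
Let $\eta=\min F'$. Choose $\delta_0\in(0,\frac12]$ such that $W_\xi\geq\eta/2$ and $W_{\xi\xi}\leq\eta/2$ whenever $0\leq P\leq\delta_0$. For such $P$ we have $P\leq J\leq1$ and $S\geq\eta P/2$. So the last term in \eqref{eP} is at most $-\eta P^2/N$.

Let $P_*(t)=\max P(\cdot,t)$. It is positive, because $v$ vanishes at the tips, and $P_*(0)=\delta$. Take $\delta<\delta_0$. As long as $P_*\leq\delta_0$, the function $N$ is largest at $z=0$, and
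\begin{equation}\label{between}
2v(0,t)-P_*z^2\leq 2v(z,t)\leq2v(0,t).
\end{equation}
In particular, $N\leq2v(0,t)=r^2\leq C(T-t)$.

At an interior maximum of $P$, the first two terms on the right of \eqref{eP} are non-positive. Suppose the maximum is attained at a tip. There $\xi=0$, $J=1$ and $v_zP_z\leq0$, so these terms are again non-positive. The tip moves with velocity $W/v_z$, which adds $WP_z/v_z\leq0$ to the time derivative of $P$. In both cases we conclude that, for almost every such $t$,
\[
P_*'\leq-\frac{cP_*^2}{T-t}.
\]
Hence $P_*\leq\delta$ up to time $T$, and integration gives $1/P_*\geq c\,\Theta$. By \eqref{between}, $R^2\geq r^2/P_*$, and $r^{-1}\cM_t$ converges to the cylinder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
In case (a), $F=1+\xi$ and Proposition \ref{long} applies.

For (b), first take $\gamma=1$ and $\mu=(1+3\xi)^{1/2}$. Then $F''=(n-\xi)\mu''-2\mu'<0$, and $F'(1)=\frac34(n-1)-2>0$ for $n\geq4$. So Proposition \ref{long} applies again. Here $m(\nu)=|B\nu|$ with $B=\operatorname{diag}(2,\dots,2,1)$. Extend all support functions with homogeneity one. The hypersurface $B^{-1}\cM_t$ has support function $s(B^{-1}x,t)$. The anisotropic mean curvature is unchanged when the same linear map is applied to the hypersurface and to the Wulff shape. Thus $B^{-1}\cM_t$ solves \eqref{flow} with mobility $1$ and energy
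\[
|B^{-1}\nu|=\tfrac12(1+3\nu_{n+1}^2)^{1/2}.
\]
Up to a constant change of the time scale, this is (b). The map $B^{-1}$ changes $R/r$ by a bounded factor and takes round cylinders about the last axis to round cylinders.

In both cases we now have $R^2/r^2\geq c\,\Theta$. Proposition \ref{speed} and Theorem \ref{main} give $\kappa_n\geq c/r$ everywhere. By Lemma \ref{CW},
\[
\max\frac{\kappa_n}{\kappa_1}\geq\frac cr\max\la\geq c\,\frac{R^2}{r^2}\geq c\,\Theta .
\]
Finally, $\max s=R$ is comparable to $((T-t)\Theta)^{1/2}$. So there is a constant $L$ such that, for $t$ close to $T$, the time $t'=T-L(T-t)$ satisfies $R(t')\geq2R(t)$. By \eqref{H},
\[
R(t)\leq R(t')-R(t)\leq2L(T-t)\max G(\cdot,t).
\]
This gives $(T-t)\max\kappa_n^2\geq c\,\Theta$.
\end{proof}

For the last theorem we use Krasnosel'ski\u{\i}'s bifurcation theorem in its form for Fredholm maps \cite{FP90}. Consider a smooth one-parameter family of elliptic equations on a closed manifold, with a branch of solutions along which the linearizations are self-adjoint. Suppose that at two parameter values the linearizations are invertible and their numbers of positive eigenvalues have different parity. Then solutions off the branch accumulate at a point of the branch between these values. The eigenvalue computation below is similar to the one for the cube in \cite{KM22}.

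\begin{proof}[Proof of Theorem \ref{wulff}]
We work with even, $O(n)$-invariant functions on $\bbS^n$. For $0<\ep\leq1$, let
\[
\gamma=\gamma_\ep=h_1+h_2,\qquad h_1=(|y|^2+\ep^2z^2)^{1/2},\qquad h_2=(\ep^2|y|^2+z^2)^{1/2}.
\]
A function $s$ with $\tau[s]>0$ and
\begin{equation}\label{soliton}
\frac{ns}\gamma-\tr\big(\tau[\gamma]\tau[s]^{-1}\big)=0
\end{equation}
generates the solution $(1-2nt)^{1/2}s$ of \eqref{supp} with $m=\gamma$. One branch of solutions of \eqref{soliton} is $s=\gamma_\ep$. The linearization there is
\[
\mathcal A_\ep u=\frac{nu}\gamma+\tr\big(\tau[\gamma]^{-1}\tau[u]\big),
\]
which is self-adjoint for the area measure $d\sigma=\det\tau[\gamma]\,dx$. Its eigenvalues depend continuously on $\ep$. They are simple on invariant functions, since an invariant eigenfunction solves a Sturm--Liouville equation and is determined by its value at a pole. The operator $\mathcal A_1=\frac12(\Delta+2n)$ is invertible and has exactly one positive eigenvalue on even functions.

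For $u=\alpha h_1+\beta h_2$, and with $\vol$ regarded as a function of the support function,
\[
\int u\,\mathcal A_\ep u\,d\sigma=n\int\frac{u^2}\gamma\,d\sigma+\frac{d^2}{dt^2}\Big|_{t=0}\vol(\gamma+tu).
\]
As $\ep\to0$, the Wulff shape tends to the cylinder $\{|y|\leq1,\ |z|\leq1\}$, whose volume we denote by $V_0$. Area measures converge weakly and mixed volumes converge. Hence the first term tends to $nV_0(n\alpha^2+\beta^2)$, and the polynomial $\vol(\gamma+tu)$ tends to $V_0(1+t\alpha)^n(1+t\beta)$. The quadratic form therefore tends to
\[
nV_0\big((2n-2)\alpha^2+(\alpha+\beta)^2\big),
\]
which is positive definite because $n\geq2$. So $\mathcal A_\ep$ has at least two positive eigenvalues for small $\ep$.

By continuity and simplicity, for some $\ep$ the second eigenvalue is positive and the third is negative. The bifurcation theorem now provides an $\ep$ and a solution $s\neq\gamma_\ep$ of \eqref{soliton} so close to $\gamma_\ep$ in $C^2$ that $\tau[s]>0$. It is smooth by elliptic regularity. If it described a homothetic copy of the Wulff shape, evenness would give $s=c\gamma_\ep$, and \eqref{soliton} would force $c=1$.
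\end{proof}

\end{document}
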